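\documentclass[12pt,a4paper]{amsart}
\usepackage{amscd,amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{set}[thm]{Setting}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{thm}
\def\bA{\mathbb A}\def\bJ{\mathbb J}\def\bP{\mathbb P}
\def\bQ{\mathbb Q}\def\bZ{\mathbb Z}
\def\fp{{\mathbb F_p}}\def\zp{{\mathbb Z_p}}\def\qp{{\mathbb Q_p}}
\def\cB{\mathscr B}\def\cC{\mathscr C}\def\cF{\mathscr F}
\def\cJ{\mathscr J}\def\cO{\mathscr O}\def\cS{\mathscr S}
\def\cY{\mathscr Y}\def\fm{\mathfrak m}\def\fo{\mathfrak o}
\def\crys{{\sf crys}}\def\et{{\sf \acute et}}\def\ev{{\sf ev}}
\def\reg{{\sf reg}}\def\zar{{\sf Zar}}\def\Spec{{\sf Spec}}
\def\Spa{{\sf Spa}}\def\GL{{\sf GL}}\def\BGL{{\sf B_\star GL}}
\def\RG{R\varGamma}\def\ol{\overline}\def\wh{\widehat}
\def\lra{\longrightarrow}

\begin{document}
\title[Crystalline Chern classes and $p$-adic regulators]
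{Crystalline Chern classes and the image of $p$-adic regulators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We give a short proof that the $p$-adic regulator of a proper smooth variety
over a number field sends the integral part of higher $K$-theory into the
finite part of Galois cohomology. Sato proved this for large $p$ under the
monodromy-weight conjecture. Neither assumption is needed here.
\end{abstract}
\maketitle

\section{\bf Introduction}

Fix a prime number $p$, a number field $K$, and a proper smooth geometrically
integral variety $V$ over $K$, and write $\ol V=V\otimes_K\ol K$. For integers
$i\ge0$ and $r$ with $2r>i+1$, the \'etale Chern character and the
Hochschild-Serre spectral sequence define the $p$-adic regulator
\[ \reg_p:K_{2r-i-1}(V)_\fo\lra H^1(K,H^i(\ol V,\qp(r))) \]
on Scholl's integral part of $K$-theory (see \S\ref{s5}). A conjecture of Bloch
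and Kato \cite{BK} predicts that its image spans the finite part $H^1_f$. The
inclusion of the image in $H^1_f$ is a local question, which is difficult at the
places above $p$. Nizio\l{} \cite{Ni} proved it for potentially good reduction.
Sato (\cite{Sa} Theorem 1.1) proved it for arbitrary reduction, assuming
$r\le p-2$ and the monodromy-weight conjecture for log crystalline cohomology.
His proof passes through $p$-adic \'etale Tate twists, de Rham-Witt homology,
log syntomic cohomology and the $C_{\sf st}$-theorem. Nekov\'a\v r and Nizio\l{}
(\cite{NN} Theorem B) later showed that, locally at $p$, the regulator of any
class, integral or not, lies in the larger group $H^1_{\sf st}$.

The aim of this paper is a short proof of Sato's theorem, which also removes
both of its assumptions.

\begin{thm}[{\bf \S\ref{s5}}]\label{main}
For every prime $p$ and all $i\ge0$ and $r$ with $2r>i+1$, the map $\reg_p$
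takes values in $H^1_f(K,H^i(\ol V,\qp(r)))$.
\end{thm}

At a place not dividing $p$ there is a familiar argument (\cite{Ne},
\cite{Sl2} \S2): the Chern class of an integral element comes from the
cohomology of the special fiber, where it vanishes for reasons of weight. We
carry this argument over to the places above $p$. Let $X$ be a semistable model
at such a place. An element of $K_{2r-i-1}(X)$ has a Chern class in the
ordinary crystalline cohomology of the singular scheme $X\otimes\fp$, and
Frobenius multiplies this class by $p^r$. We evaluate it on Fontaine's period
rings. After a Frobenius twist, the evaluation factors locally through the
smooth components of the special fiber, so the result is zero by weights. On
the other hand, the result is the \'etale Chern class with its coefficients
extended to $B_\crys$. Its vanishing gives the condition that defines $H^1_f$.

Beyond the standard formalism of cohomology and Chern classes, we use two
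theorems: the Weil conjectures (\cite{D}, \cite{KM}), and the primitive
comparison theorem for $\fp$-cohomology (\cite{Sz}, Theorem \ref{prim} below).
We need no log structures, no syntomic cohomology, and neither the
$C_\crys$- nor the $C_{\sf st}$-theorem. Galois groups can be treated as
abstract groups, because a continuous $1$-cocycle that bounds abstractly also
bounds continuously. This replaces the theory of continuous cohomology in the
appendix of \cite{Sa}. We do not reprove the other results of \cite{Sa}, on
cycle classes and on the cohomology of $p$-adic \'etale Tate twists.

Several ingredients are borrowed. The period map is that of Faltings \cite{Fa}
(cf.\ \cite{AI}, \cite{Be}, \cite{TT}), applied here to a singular scheme
without log structure. Proposition \ref{comp} is a variant of \cite{TT} Theorem
1.1 and \cite{BMS} Theorem 5.7. Comparing Chern classes by way of line bundles
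and $\BGL$ is the method of \cite{Ni} and \cite{NN}. The Frobenius twist is a
form of Dwork's trick (cf.\ \cite{BO}), and the weights of the special fiber
are also estimated from its strata in \cite{Sa}. The new point is to combine
these through the vanishing statement of Theorem \ref{van}.

The period map is set up in \S\ref{s2}, and the vanishing statement is proved
in \S\ref{s3}. In \S\ref{s4} we compare the two Chern classes, and in
\S\ref{s5} we deduce Theorem \ref{main}.

\section*{\bf Notation}

The cohomology of an inverse system of sheaves $\cF=(\cF_n)_{n\ge1}$ means
$\RG(-,\cF)=R\varprojlim_n\RG(-,\cF_n)$, as in \cite{J}. We write $\zp(r)$ for
the system $(\mu_{p^n}^{\otimes r})_n$. Complexes are regarded as objects of
derived $\infty$-categories, and a functor from schemes to complexes is
extended to simplicial schemes $Z_\star$ by totalization. For a field $k$,
$H^*(k,-)$ is continuous Galois cohomology. For a profinite group $G$, we write
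$G^\delta$ for the underlying abstract group. For a scheme $Z$ we put
$Z_\fp=Z\otimes_\bZ\fp$. Divided powers are written $y^{[k]}$, and are always
compatible with those on $(p)$.

\section{\bf Crystalline period map}\label{s2}

The following setting is in force in \S\S\ref{s2}--\ref{s4}.

\begin{set}\label{set}
Let $K$ be a finite extension of $\qp$ with integer ring $O_K$ and absolute
Galois group $G$. Let $C$ be the completion of $\ol K$, and let
$\fm\subset O_C$ and $\fm^\flat\subset O_C^\flat$ be the maximal ideals. Let
$\cS$ be the category of separated $O_K$-schemes of finite type with smooth
generic fiber. For $Z\in\cS$, let $\wh Z_K$ be the adic generic fiber of the
$p$-adic completion of $Z$, and let $\wh Z_C$ be its base change to $C$.
\end{set}

These spaces are quasi-compact and quasi-separated. The space $\wh Z_K$ is open
in the analytification of $Z_K$, and equals it when $Z$ is proper.

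Let $T$ be $\wh Z_K$ or $\wh Z_C$, with its pro-\'etale topology. The affinoid
perfectoid objects $U$ form a basis (\cite{Sz} Proposition 4.8). Put
$R_U=\wh\cO{}^+(U)$, and let $A_n(U)$ be the PD-envelope of Fontaine's
surjection $W_n(R_U^\flat)\to R_U/p$. Let $\bA_n$ be the associated sheaf, and
put $\bJ_n=\ker(\bA_n\to\cO^+/p)$ and $\bA=(\bA_n)_n$. For $T=\Spa(C,O_C)$ we
have $\RG(T,\bA)=A_\crys$. Fix a generator $\epsilon$ of $\zp(1)$ over $\ol K$
and put $t=\log[\epsilon]$. Recall that $[\epsilon]-1$ divides $t$ in
$A_\crys$, and that $B_\crys=A_\crys[1/t]$ is a $\qp$-algebra
(\cite{Fo}, cf.\ \cite{TT} \S2.1).

For $y\in\bJ_n$ we have $(1+y)^{p^n}=1$, because
$\binom{p^n}{k}y^k=p^n(p^n-1)\dotsm(p^n-k+1)y^{[k]}$. So for a unit $u$ of
$\cO^+$ and a local lift $\tilde u\in\bA_n$ of $u\bmod p$, the power
$\tilde u^{p^n}$ depends only on $u$. This gives a commutative diagram with
exact rows
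\begin{equation}\label{kummer}
\begin{CD}
1@>>>\mu_{p^n}@>>>(\cO^+)^\times@>{p^n}>>(\cO^+)^\times@>>>1\\
@. @VVV @VV{u\mapsto\tilde u^{p^n}}V @VV{\text{mod }p}V\\
1@>>>1+\bJ_n@>>>\bA_n^\times@>>>(\cO^+/p)^\times@>>>1.
\end{CD}
\end{equation}
It is a diagram of inverse systems in $n$, with transition map $u\mapsto u^p$
on the upper middle term and the identity on the right-hand terms. The left
vertical arrow followed by $\log:1+\bJ_n\to\bA_n$ is a map $\zp(1)\to\bA$. It
sends $\epsilon$ to $t$, as one sees from the lifts $[\epsilon^{1/p^n}]$. Its
powers $\zp(r)\to\bA$ induce maps
\[ \iota:\RG(Z_K,\zp(r))\lra\RG(\wh Z_K,\bA)\qquad(r\ge0), \]
which are functorial in $Z$ and compatible with products.

We next map crystalline cohomology to the same target. Let $\cC$ be the big
Zariski crystalline topos of $\fp$ over $\zp$. Its site consists of the
PD-thickenings $S\subset S'$ with $S$ an $\fp$-scheme and $p$ nilpotent on $S'$
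(under a large enough bound on cardinality). Let $\cO$ be its structure sheaf
and $\cJ$ the PD-ideal. We identify an $\fp$-scheme $Y$ with the sheaf
$(S\subset S')\mapsto Y(S)$, and put $\RG_\crys(\cY)=\RG(\cY,\cO)$ for any
$\cY\in\cC$. For a scheme this is the usual crystalline cohomology over $\zp$,
and the absolute Frobenius $F$ induces its Frobenius operator $\varphi$.

For $\cF\in\cC$, let $\ev(\cF)$ be the inverse system of sheaves on $T$
associated with the presheaves
\[ U\longmapsto\cF\big(\Spec(R_U/p)\subset\Spec(A_n(U))\big)\qquad(n\ge1). \]
In particular $\ev(\cO)=\bA$.

\begin{lem}\label{topos}
The functor $\ev$ is the inverse image functor of a morphism of topoi.
\end{lem}
\begin{proof}
Applied to presheaves $\cF$, the formula commutes with colimits and with finite
limits. It remains to see that it turns covering sieves into isomorphisms. For
this it suffices that a Zariski covering of $\Spec(R_U/p)$ be refined by a
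covering of $U$. Such a covering is refined by principal open sets $D(f_j)$,
where $f_1,\dots,f_k\in R_U$ generate the unit ideal modulo $p$. The rational
subsets $U_j=\{|f_j|=1\}$ cover $U$, and $f_j$ is a unit in $R_{U_j}$.
\end{proof}

Consequently, each global section $s$ of $\ev(\cY)$ defines a pull-back map
\[ s^*:\RG_\crys(\cY)\lra\RG(T,\bA), \]
which is compatible with products and natural in the pair $(\cY,s)$. Take
$T=\wh Z_K$. If $U$ lies over the completion of an affine open subset
$\Spec(B)\subset Z$, we have a homomorphism $B/p\to R_U/p$. These homomorphisms
glue to a section $s_Z$ of $\ev(Z_\fp)$. The \emph{period map} is
\[ \rho=s_Z^*:\RG_\crys(Z_\fp)\lra\RG(\wh Z_K,\bA). \]
It is functorial in $Z$, since the rings $A_n(U)$ are functorial in $R_U$.

\begin{lem}\label{c1}
For a line bundle $L$ on a simplicial object $Z_\star$ of $\cS$, we have
$\iota(c_1^\et(L))=\rho(c_1^\crys(L))$.
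\end{lem}
\begin{proof}
The pull-back of $L$ to $\wh Z_{\star,K}$ is an invertible $\cO^+$-module. Let
$\lambda\in H^1(\wh Z_{\star,K},(\cO^+)^\times)$ be its class. The upper row of
\eqref{kummer} maps to the Kummer sequence for $\cO^\times$, so its connecting
map sends $\lambda$ to the pull-back of $c_1^\et(L)$. By definition
(\cite{BI}), $c_1^\crys(L)$ is obtained from the class of $L$ on
$Z_{\star,\fp}$ by applying the connecting map of
\[ 1\lra1+\cJ\lra\cO^\times\lra(\cO/\cJ)^\times\lra1 \]
and then $\log$. The functor $\ev$ carries this sequence to the lower row of
\eqref{kummer}, and $s_Z^*$ carries the class of $L$ to $\lambda\bmod p$. The
lemma now follows from the commutativity of \eqref{kummer}.
\end{proof}

Finally we pass to $C$ and invert $t$.

\begin{defn}
For $Z\in\cS$, put $\cB(Z)=\RG(\wh Z_C,\bA)[1/t]$, a complex of
$B_\crys$-modules with a semilinear action of $G^\delta$. Put
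$\RG_B(Z)=\RG(G^\delta,\cB(Z))$, and write $H^*_B(Z)$ for its cohomology. Let
\[ \beta:\RG(\wh Z_K,\bA)\lra\RG_B(Z) \]
be the pull-back along the $G$-invariant morphism $\wh Z_C\to\wh Z_K$.
\end{defn}

The groups $H^*_B(Z)$ are $\qp$-vector spaces, and $\beta$ is compatible with
products. The functor $\RG_B$ satisfies Zariski descent, because inverting $t$
and applying $\RG(G^\delta,-)$ preserve Mayer-Vietoris triangles.

\begin{prop}\label{comp}
\begin{enumerate}
\item[(1)] If $Z\in\cS$ is proper over $O_K$, then the natural
$G^\delta$-equivariant map
$\RG(Z_{\ol K},\zp)\otimes_\zp B_\crys\to\cB(Z)$ is an isomorphism.
\item[(2)] Let $E$ be a vector bundle of rank $N$ on a simplicial object
$Z_\star$ of $\cS$, and put $h=\beta\iota(c_1^\et(\cO(1)))\in H^2_B(\bP(E))$.
Then $H^*_B(\bP(E))$ is free over $H^*_B(Z_\star)$ on $1,h,\dots,h^{N-1}$. In
particular, pull-back to the flag bundle of $E$ is injective on $H^*_B$.
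\end{enumerate}
\end{prop}

We deduce this from the following result.

\begin{thm}[\cite{Sz} Theorem 1.3]\label{prim}
Let $f:T'\to T$ be a proper smooth morphism of rigid analytic varieties over
$C$. For each $b$, the kernel and the cokernel of the map of \'etale sheaves
$(R^bf_*\fp)\otimes\cO^+_T/p\to R^bf_*(\cO^+_{T'}/p)$ are killed by $\fm$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{comp}]
In (2) we may argue in each simplicial degree, so we assume that $Z_\star$ is a
scheme $Z$. In both parts we may forget the action of $G^\delta$ and trivialize
$\zp(1)$ by $\epsilon$. Define $f:T'\to T$ and a perfect complex $M$ of
$\zp$-modules with a map $M\to\RG(T',\zp)$ as follows. In (1), $f$ is
$\wh Z_C\to\Spa(C,O_C)$ and $M=\RG(Z_{\ol K},\zp)$. In (2), $f$ is
$\wh{\bP(E)}_C\to\wh Z_C$ and $M=\bigoplus_{j=0}^{N-1}\zp[-2j]$, mapped by the
powers of $c_1^\et(\cO(1))$. In both cases $Rf_*\fp$ is the constant complex
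$M\otimes^L\fp$, because proper direct images of torsion sheaves commute with
analytification (\cite{Hu} Theorem 3.7.2). Let $Q$ be the cone of
\[ M\otimes^L_\zp\RG(T,\bA)\lra\RG(T',\bA). \]
It is a derived $p$-complete complex of $A_\crys$-modules. Since
$\iota(\epsilon)=t$, it suffices in both cases to show that $Q[1/t]=0$.

Let $U$ be affinoid perfectoid over $C$. The kernel of $W(R_U^\flat)\to R_U$ is
generated by $\xi=[p^\flat]-p$, and $p^\flat$ is a non-zero-divisor in
$R_U^\flat$. Hence $A_n(U)$ is flat over $\bZ/p^n$, and $A_1(U)$ is free over
$R_U^\flat/(p^\flat)^p$ on the elements $\xi^{[pk]}$, $k\ge0$ (\cite{Br}
Proposition 6.1.2, \cite{TT} \S2.1). Frobenius identifies
$R_U/p=R_U^\flat/p^\flat$ with $R_U^\flat/(p^\flat)^p$. Thus $\bA_1$ is a
direct sum of copies of $\cO^+/p$, on which $\fm^\flat$ acts through $\fm$.

The pro-\'etale cohomology of an \'etale sheaf is its \'etale cohomology
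(\cite{Sz} Corollary 3.17), which commutes with direct sums on $T$ and $T'$.
Theorem \ref{prim} therefore shows that the cohomology of $Q\otimes^L\bZ/p$ is
killed by $[a]$ for all $a\in\fm^\flat$. As every such $a$ is an $n$-th power
in $\fm^\flat$, the same holds for $Q\otimes^L\bZ/p^n$. Now
$[\epsilon]-1=\sum_jp^j[a_j]$ with all $a_j\in\fm^\flat$, so $[\epsilon]-1$
kills $H^*(Q\otimes^L\bZ/p^n)$ for every $n$. By the Milnor sequence for
$Q=R\varprojlim_n Q\otimes^L\bZ/p^n$, its square kills $H^*(Q)$. Hence so does
$t^2$.
\end{proof}

\section{\bf Vanishing of Frobenius eigenclasses}\label{s3}

In this section $X$ is a regular scheme, projective and flat over $O_K$, whose
reduced special fiber is a simple normal crossing divisor with components
$Y_1,\dots,Y_d$. For non-empty $J\subset\{1,\dots,d\}$, the scheme
$Y_J=\bigcap_{j\in J}Y_j$ is smooth and projective over $\fp$. We use the
following form of the Weil conjectures (\cite{KM} Theorem 1): the space
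$H^b_\crys(Y_J)\otimes\bQ$ is finite-dimensional over $\qp$, and the
eigenvalues of $\varphi$ on it are algebraic numbers of complex absolute value
$p^{b/2}$.

\begin{thm}\label{van}
Let $\gamma\in H^q_\crys(X_\fp)$ satisfy $\varphi(\gamma)=p^r\gamma$, where
$q<2r$. Then $\rho(\gamma)$ is torsion.
\end{thm}
\begin{proof}
Let $\cY\subset X_\fp$ be the union of the subsheaves $Y_1,\dots,Y_d$ in $\cC$.
Its sections are the morphisms that factor locally through some $Y_j$, and it
is stable under $F$. The finite covering of $\cY$ by these subsheaves gives a
$\varphi$-equivariant Mayer-Vietoris spectral sequence
\[ E_1^{a,b}=\bigoplus_{|J|=a+1}H^b_\crys(Y_J)\Longrightarrow
   H^{a+b}_\crys(\cY). \]
So the eigenvalues of $\varphi$ on $H^q_\crys(\cY)\otimes\bQ$ have absolute
value at most $p^{q/2}<p^r$. Hence $\gamma|_\cY$ is torsion.

Write the divisor of $p$ on $X$ as $\sum_je_jY_j$, and choose $\nu$ with
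$p^\nu\ge\sum_je_j$. We claim that the section $F^\nu\circ s_X$ of
$\ev(X_\fp)$ lies in the subsheaf $\ev(\cY)$. This is a local question, so we
may work over an affine open subset $\Spec(B)\subset X$ on which each $Y_j$ has
an equation $y_j$. Then $p$ is a unit times $\prod_jy_j^{e_j}$. At any point of
the adic generic fiber, an index $j$ for which $|y_j|$ is smallest satisfies
$|y_j|^{p^\nu}\le|p|$. Thus the rational subsets
$\{|y_j^{p^\nu}|\le|p|\}$ form a covering. If $U$ lies over the $j$-th of them,
then $y_j^{p^\nu}\in pR_U$, so the composite
\[ B/p\overset{F^\nu}{\lra}B/p\lra R_U/p \]
kills $y_j$. That is, $F^\nu\circ s_X$ factors through $Y_j$ on $U$, which
proves the claim.

By the claim, $\rho\circ\varphi^\nu=(F^\nu\circ s_X)^*$ factors through the
restriction to $\cY$. Therefore
$p^{r\nu}\rho(\gamma)=\rho(\varphi^\nu(\gamma))$ is torsion.
\end{proof}

\section{\bf Comparison of Chern classes}\label{s4}

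We first recall Gillet's construction (\cite{Gi} Proposition 2.15, Definition
2.22). Let $X\in\cS$ and $x\in K_m(X)$ with $m>0$. The Hurewicz map sends $x$
to a class in $H^{-m}(X_\zar,\bZ[\BGL(\cO_X)])$. Since $X$ is noetherian of
finite dimension, this class comes from $H^{-m}(X_\zar,\bZ[\BGL_N(\cO_X)])$ for
some $N$. We fix such a lift.

Let $\cF$ be a contravariant functor from $\cS$ to complexes that satisfies
Zariski descent, and regard $\BGL_N$ as a simplicial $O_K$-scheme. A local
section of $\BGL_N(\cO_X)$ is a morphism from an open subset of $X$ to a term
of $\BGL_N$. Pulling back along these morphisms defines a pairing
$\bZ[\BGL_N(\cO_X)]\otimes\cF(\BGL_N)\to\cF|_{X_\zar}$. Our lift therefore
gives a homomorphism
\[ x^*:H^{2r}(\cF(\BGL_N))\lra H^{2r-m}(\cF(X)), \]
which is \emph{natural in $\cF$}. For $\cF(Z)=\RG(Z_K,\zp(r))$, it sends the
Chern class $c_r^\et(E)$ of the universal bundle $E$ to the \'etale Chern class
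$c_r^\et(x)\in H^{2r-m}(X_K,\zp(r))$ of $x|_{X_K}$.

\begin{prop}\label{chern}
For $x$ as above and $r\ge1$, there is a class
$\gamma\in H^{2r-m}_\crys(X_\fp)$ such that
\[ \varphi(\gamma)=p^r\gamma\qquad\text{and}\qquad
   \beta\rho(\gamma)=\beta\iota(c_r^\et(x)). \]
\end{prop}
\begin{proof}
The universal bundle on the smooth simplicial $\fp$-scheme $\BGL_{N,\fp}$ has a
crystalline Chern class $c_r^\crys$ (\cite{BI}; cf.\ \cite{Gi} Lemma 2.4 for
the passage to simplicial schemes). Its pull-back to the flag bundle is the
$r$-th elementary symmetric function of the classes $c_1^\crys(L_j)$, where
$L_1,\dots,L_N$ are the graded pieces of the universal flag. This pull-back map
is injective and $F^*L_j=L_j^{\otimes p}$, so
$\varphi(c_r^\crys)=p^rc_r^\crys$. Let $c_r^\crys(E)$ be the pull-back of
$c_r^\crys$ to $\BGL_N$ over $O_K/p$.

The class $c_r^\et(E)$ also becomes the $r$-th elementary symmetric function of
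the $c_1^\et(L_j)$ on the flag bundle. By Lemma \ref{c1} and the
multiplicativity of $\rho$, $\iota$ and $\beta$, the classes
$\beta\rho(c_r^\crys(E))$ and $\beta\iota(c_r^\et(E))$ agree on the flag
bundle. By Proposition \ref{comp}\,(2) they agree in $H^{2r}_B(\BGL_N)$.

Put $\gamma=x^*(c_r^\crys(E))$. Both assertions follow from the naturality of
$x^*$, applied to the transformations $\varphi$, $\beta\rho$ and $\beta\iota$.
\end{proof}

\section{\bf Proof of the main theorem}\label{s5}

We return to the notation of the introduction, and put $m=2r-i-1>0$. On $K_m$
the $r$-th Chern character is $(-1)^{r-1}c_r/(r-1)!$, so we may define $\reg_p$
by means of $c_r^\et$. It commutes with pull-backs and with extension of the
base field.

Let $W$ be a $p$-adic representation of the absolute Galois group of $K$. A
class in $H^1(K,W)$ lies in $H^1_f(K,W)$ if its restriction at every finite
place $v$ lies in the subspace
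\[ H^1_f(K_v,W)=\begin{cases}
\ker\big(H^1(K_v,W)\to H^1(I_v,W)\big)&(v\nmid p),\\
\ker\big(H^1(K_v,W)\to H^1(K_v,W\otimes_\qp B_\crys)\big)&(v\mid p),
\end{cases} \]
where $I_v$ is the inertia group (\cite{BK}).

For each finite place $v$, de Jong's theorem \cite{dJ} provides an alteration
$\pi:V'\to V\otimes_KK_v$ such that $V'$ has a projective strictly semistable
model $X'$ over the integers of a finite extension of $K_v$. An element of
$K_m(V)\otimes\bQ$ belongs to $K_m(V)_\fo$ if, for every $v$, its pull-back to
$V'$ comes from $K_m(X')\otimes\bQ$. This condition does not depend on the
choices (\cite{Sl1} \S1). Theorem \ref{main} will follow from a local
statement.

\begin{thm}\label{local}
Let $v$ be a finite place of $K$. Let $X$ be a regular scheme, projective and
flat over the integers of $K_v$, whose reduced special fiber $Y$ is a simple
normal crossing divisor. Put $H^b=H^b(X_{\ol{K_v}},\qp)$. Then for every
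$x\in K_m(X)$, the class $c_r^\et(x)$ vanishes in $H^{i+1}(r)$, and
$\reg_p(x)$ lies in $H^1_f(K_v,H^i(r))$.
\end{thm}
\begin{proof}
Suppose first that $v\nmid p$. Then $c_r^\et(x)$ is the restriction of a class
in $H^{i+1}(X,\qp(r))$, and this group equals $H^{i+1}(Y,\qp(r))$ by proper
base change. Let $\ol Y$ be the geometric special fiber. The weights of
$H^b(\ol Y,\qp(r))$ are at most $b-2r$ (\cite{D} 3.3.4), hence negative for
$b\le i+1$. The Hochschild-Serre spectral sequence over the residue field now
gives $H^{i+1}(Y,\qp(r))=0$. So $c_r^\et(x)$ is zero rationally.

Suppose next that $v\mid p$, and use Setting \ref{set} for the field $K_v$. Let
$\gamma\in H^{i+1}_\crys(X_\fp)$ be the class given by Proposition \ref{chern}.
Since $i+1<2r$, Theorem \ref{van} shows that $\rho(\gamma)$ is torsion. As
$H^{i+1}_B(X)$ is a $\qp$-vector space, we obtain
\begin{equation}\label{zero}
\beta\iota(c_r^\et(x))=\beta\rho(\gamma)=0.
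\end{equation}
Under the isomorphism of Proposition \ref{comp}\,(1), the map $\beta\iota$ is
the composite
\[ \RG(X_{K_v},\zp(r))\to\RG\big(G^\delta,\RG(X_{\ol{K_v}},\zp(r))\big)
   \to\RG\big(G^\delta,\RG(X_{\ol{K_v}},\zp)\otimes B_\crys\big), \]
where the second arrow is given by $\epsilon^{\otimes r}\mapsto t^r$. It
therefore induces a morphism from the Hochschild-Serre spectral sequence to the
hypercohomology spectral sequence of $G^\delta$. On $E_2$-terms this is the
evident map
\[ H^a(K_v,H^b(r))\lra H^a(G^\delta,H^b\otimes_\qp B_\crys). \]
The map is injective for $a=0$, so \eqref{zero} shows that $c_r^\et(x)$
vanishes in $H^{i+1}(r)$. In both spectral sequences $E_\infty^{1,i}$ is a
subgroup of $E_2^{1,i}$, and $\reg_p(x)$ is by definition the class of
$c_r^\et(x)$ in that subgroup. Hence \eqref{zero} also shows that $\reg_p(x)$
maps to zero in $H^1(G^\delta,H^i\otimes B_\crys)$. In other words, a
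continuous cocycle representing $\reg_p(x)$ has the form $g\mapsto gw-w$ for
some $w\in H^i\otimes B_\crys\cong H^i(r)\otimes B_\crys$. This says exactly
that $\reg_p(x)\in H^1_f(K_v,H^i(r))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x\in K_m(V)_\fo$, fix a finite place $v$, and take $\pi$, $V'$ and $X'$ as
above. Regarded as a scheme over the integers of $K_v$, the model $X'$
satisfies the hypotheses of Theorem \ref{local}. Hence
\[ \pi^*\big(\reg_p(x)|_{K_v}\big)=\reg_p(\pi^*x)\in
   H^1_f\big(K_v,H^i(V'\otimes_{K_v}\ol{K_v},\qp(r))\big). \]
On \'etale cohomology, $\pi^*$ has the Galois-equivariant retraction
$\deg(\pi)^{-1}\pi_*$, and $H^1_f(K_v,-)$ is a functor of the representation.
Applying the retraction, we find that $\reg_p(x)|_{K_v}$ lies in
$H^1_f(K_v,H^i(\ol V,\qp(r)))$. Since $v$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
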